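\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}
\usepackage[a4paper,hmargin=3cm]{geometry}
\newcommand{\EC}{\mathbb{C}}
\newcommand{\trace}{\operatorname{tr}}
\newcommand{\loc}{\mathrm{loc}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{Flexibility and Failure of Partial Regularity for the Complex Monge-Amp\`ere Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine all limits of smooth plurisubharmonic solutions of
$\det(u_{i\bar j})=f$ on a ball in $\EC^n$, $n\ge2$, where $f$ is smooth and
positive. The potentials can converge in $L^1_{\loc}$ to $v$, with complex
Hessians converging in measure to $A$, if and only if $\det A=f$ and
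$(v_{i\bar j})\ge A\ge0$. In particular every subsolution is a limit of smooth
solutions.

We also show that Bedford-Taylor solutions have no partial regularity. There
are bounded solutions which are discontinuous almost everywhere, and they are
dense among all subsolutions.

As a consequence of the first result, any measurable positive Hermitian field
with determinant $f$ is, off a set of small measure, the complex Hessian of a
decreasing limit of smooth solutions.
\end{abstract}

\section{Introduction}
Weak solutions of the complex Monge-Amp\`ere equation
\begin{equation}\label{MA}
\det(u_{i\bar j})=f
\end{equation}
need not be smooth when $f$ is smooth and positive. The standard example
$(1+|z_1|^2)|z'|^{2-2/n}$, with $z'=(z_2,\dots,z_n)$, is singular along a complex
line \cite{BD}. Wang and Wang found a solution which is not Dini continuous
\cite{WW}; see \cite{WW2} for further examples.

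The positive results start from some control of the solution. In 2007 Savin
\cite{Savin} proved regularity of solutions that are uniformly close to a smooth
one. In 2011 B{\l}ocki and Dinew \cite{BD} proved that $W^{2,p}$ solutions with
$p>n(n-1)$ are smooth. Recently Deng, Hu, Huang, Liu, Sheng and Zhang
\cite{DHHLSZ} reached the optimal H\"older threshold $C^{1,\alpha}$,
$\alpha>1-2/n$; see \cite{JLZ} for Hessian equations. This leaves the question of
what the equation alone implies. Is a bounded solution smooth on some open
set? Do smooth solutions, or their Hessians, have any compactness?

For the real Monge-Amp\`ere equation in $\mathbb R^n$, limits of convex solutions
are solutions. Mooney \cite{Mooney} proved that every solution is smooth
outside a closed set of zero $(n-1)$-dimensional Hausdorff measure. In the
complex case Cegrell \cite{Cegrell} showed that the operator is discontinuous
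in $L^1_{\loc}$, and Lelong \cite{Lelong} showed that solutions with $f=0$ are
dense among plurisubharmonic functions. Lelong's theorem concerns the totally
degenerate equation, which imposes no lower bound on the Hessian. We show that
the nondegenerate equation is as flexible as that lower bound allows.

Throughout, $B\subset\EC^n$ is the unit ball, $n\ge2$, $f\in C^\infty(\overline B)$
and $f>0$ on $\overline B$. Plurisubharmonic functions are not identically
$-\infty$. We write $Hv=(v_{i\bar j})$, a nonnegative matrix of measures, and
identify densities with measures. A \emph{solution} is a locally bounded
plurisubharmonic function satisfying \eqref{MA} in the Bedford-Taylor sense. It
is \emph{smooth} if it lies in $C^\infty(\overline B)$. A measurable field $A$ of
positive definite Hermitian matrices is \emph{admissible} if $\det A=f$ almost
everywhere. A \emph{subsolution} is a plurisubharmonic function $v$ with $Hv\ge A$
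for some admissible $A$.

\begin{theorem}[Limits of Smooth Solutions]\label{thm:limits}
Let $v$ be plurisubharmonic in $B$ and let $A$ be a measurable field of Hermitian
matrices. The following are equivalent.
\begin{enumerate}
\item[(i)] There are smooth solutions $u_k$ with $u_k\to v$ in $L^1_{\loc}(B)$ and
$Hu_k\to A$ in measure.
\item[(ii)] $A$ is admissible and $Hv\ge A$.
\end{enumerate}
If $v\in C(\overline B)$, the sequence in (i) can be chosen so that
\begin{equation}\label{oneSided}
\limsup_{k\to\infty}\ \max_{\overline B}\,(u_k-v)\le0 .
\end{equation}
\end{theorem}

Take $f=1$. Then any bounded measurable Hermitian metric with Euclidean volume
form, K\"ahler or not, is an almost everywhere limit of Ricci-flat K\"ahler metrics
with that volume form and locally bounded mass. Indeed (ii) holds with
$v=C|z|^2$. So an $L^1$ bound for the potential gives no compactness for the
Hessian, even in measure.

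Our second result concerns a single bounded solution.

\begin{theorem}[Failure of Partial Regularity]\label{thm:irregular}
Every subsolution is an $L^1_{\loc}$ limit of bounded solutions $u$ with the
following properties.
\begin{enumerate}
\item[(a)] The open set $\{u<\inf_Bu+\eta\}$ is dense in $B$ for every $\eta>0$, while
$u>\inf_Bu$ almost everywhere. In particular $u$ is discontinuous at almost
every point.
\item[(b)] There is no nonempty open set on which $u$ is continuous, or belongs to
$W^{2,1}$, or belongs to $W^{1,p}$ with $p>2$.
\end{enumerate}
\end{theorem}

Every bounded plurisubharmonic function lies in $W^{1,2}_{\loc}$, so the range of
$p$ is optimal.

Iterating Theorem~\ref{thm:limits} gives an analogue of Alberti's Lusin theorem
for gradients \cite{Alberti}.

\begin{corollary}[Prescribed Complex Hessian]\label{cor:lusin}
Let $A$ be admissible and $\varepsilon>0$. There are a compact set $E\subset B$ with
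$|B\setminus E|<\varepsilon$ and a decreasing sequence of smooth solutions whose
limit $u$ is plurisubharmonic and satisfies $Hu=A$ as measures on $E$.
\end{corollary}

These results have three limitations. They do not decide whether
\emph{continuous} solutions are partially regular. The sequence in
Theorem~\ref{thm:limits} is not claimed to be uniformly bounded below. The limit
in Corollary~\ref{cor:lusin} may be unbounded, and we do not prove that it can
be chosen bounded.

Both proofs change the boundary values near complex hyperplanes. For
Theorem~\ref{thm:limits} we first concentrate the excess mass $\det Hv-f$ at
finitely many logarithmic poles. Approximation by functions with many poles
goes back to Poletsky \cite{Poletsky} and Nivoche \cite{Nivoche}; here an explicit
local construction suffices. The main step is to remove the poles without
changing the function much. Adding a small multiple of $\log|\zeta_n|$ turns a
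pole at $\zeta=0$ into a multiple of $\log|\Phi|$, where $\Phi$ is a polynomial map
which omits values arbitrarily close to $0$. Replacing $0$ by such a value gives
a smooth barrier which still looks like a pole but carries no mass.

\section{Subsolutions and two model functions}
We use the following known results.
\begin{enumerate}
\item[(D)] For $\varphi\in C(\partial B)$ there is a unique solution in
$C(\overline B)$ with boundary values $\varphi$ \cite{BT76}. It is smooth if $\varphi$
is smooth \cite{CKNS}.
\item[(C)] Let $D$ be a bounded open set and let $w_1,w_2\in C(\overline D)$ be
plurisubharmonic. If $\det Hw_1\ge\det Hw_2$ in $D$ and $w_1\le w_2$ on $\partial D$,
then $w_1\le w_2$ in $D$. Also $\det H(w_1+w_2)\ge\det Hw_1+\det Hw_2$. The operator
is continuous under uniform limits and under decreasing limits that are
bounded \cite{BT82}.
\item[(K)] If $\sigma>1$ and $0\le g\in L^\sigma(B)$, there is a plurisubharmonic
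$h\in C(\overline B)$ with $\det Hh=g$, $h|_{\partial B}=0$ and
$\sup|h|\le C_{n,\sigma}\|g\|_{L^\sigma}^{1/n}$ \cite{Kolodziej}.
\end{enumerate}
Plurisubharmonic functions which are uniformly bounded above and converge in
measure to a plurisubharmonic function converge in $L^1_{\loc}$. This follows from
the compactness theorem for subharmonic functions \cite[Theorem 3.2.12]{Hormander}.
For matrices, $|\cdot|$ is the operator norm.

\begin{lemma}\label{lem:sub}
A plurisubharmonic function $v$ is a subsolution if and only if
\begin{equation}\label{traceIneq}
\trace(MHv)\ge nf^{1/n}
\end{equation}
for every constant Hermitian $M>0$ with $\det M=1$. The property is local, and is
preserved by finite maxima and by adding plurisubharmonic functions. Every
solution is a subsolution. A subsolution in $C(\overline B)$ satisfies
$\det Hv\ge f$ in the Bedford-Taylor sense.
\end{lemma}

\begin{proof}
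A subsolution satisfies \eqref{traceIneq} by the arithmetic-geometric mean
inequality. Conversely, let $A_0$ be the density of the absolutely continuous
part of $Hv$. Applying \eqref{traceIneq} to a countable dense set of matrices $M$
gives $\det A_0\ge f$ almost everywhere. Then $A=(f/\det A_0)^{1/n}A_0$ is admissible
and $Hv\ge A$.

For fixed $M$, subtracting a smooth function which satisfies \eqref{traceIneq} with
equality turns \eqref{traceIneq} into subharmonicity in suitable linear
coordinates. This gives the stability properties. Solutions satisfy
\eqref{traceIneq} by the mixed Monge-Amp\`ere inequality \cite{Dinew}. The last
assertion follows from Lemma~\ref{lem:smooth} in the appendix and continuity
under uniform limits.
\end{proof}

The first model function moves mass to the center of an ellipsoid.

\begin{lemma}\label{lem:radial}
Let $q$ be a positive definite Hermitian form, $Q=Hq$, $0<\theta<1$, $r>0$ and
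$E=\{q\le r^2\}$. There is a function $\psi\le0$ which vanishes outside $E$ and is
locally $C^{1,1}$ away from $0$, such that
\[
0<Q+H\psi\le\frac{r^2}{q}\,Q,\qquad \det(Q+H\psi)=\theta\det Q
\qquad\text{on }\{0<q<r^2\}.
\]
Moreover $\int|\psi|\le r^2|E|/n$, and $\psi=c\log|z|+O(1)$ near $0$ for some $c>0$.
\end{lemma}

\begin{proof}
We may assume $q=|z|^2$. Define $\rho$ on $(0,r^2]$ by
\[
(s\rho'(s))^n=\theta s^n+(1-\theta)r^{2n},\qquad \rho(r^2)=r^2,
\]
and put $\psi=\rho(q)-q$ on $E$. We have $1\le\rho'\le r^2/s$ and $\rho'(r^2)=1$.
Hence $\psi$ extends by zero as a $C^{1,1}$ function across $\partial E$, and
$r^2\log(q/r^2)\le\psi\le0$ on $E$. This gives the integral bound. The eigenvalues of
$H(\rho\circ q)$ are $\rho'$, with multiplicity $n-1$, and
$(s\rho')'=\theta/(\rho')^{n-1}$. Finally $s\rho'=(1-\theta)^{1/n}r^2+O(s^n)$, which
gives the logarithmic pole.
\end{proof}

The second model function removes a pole. Let $e_1=(1,0,\dots,0)$.

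\begin{lemma}\label{lem:omit}
For an integer $k\ge1$ put $\Phi(\zeta)=\zeta_n(\zeta_1^k,\dots,\zeta_n^k)$. Then
\begin{equation}\label{PhiSize}
|\zeta_n|^{k+1}\le|\Phi|\le|\zeta|^{k+1},\qquad
\log|\Phi|=\log|\zeta_n|+k\log|\zeta|+O_{n,k}(1).
\end{equation}
For every $\delta>0$ the function $\log|\Phi-\delta e_1|$ is smooth and
plurisubharmonic on $\EC^n$, and its complex Hessian has determinant zero.
\end{lemma}

\begin{proof}
The estimates are immediate. Since $n\ge2$, the equation $\Phi(\zeta)=\delta e_1$
forces the last component $\zeta_n^{k+1}$ to vanish. Then $\Phi(\zeta)=0$, a
contradiction. So $\Phi-\delta e_1$ maps $\EC^n$ holomorphically to
$\EC^n\setminus\{0\}$, where $\log|\cdot|$ is smooth and plurisubharmonic with
degenerate complex Hessian.
\end{proof}

\section{Limits of smooth solutions}
We say that a subsolution $\phi$ \emph{has poles} $x_1,\dots,x_N\in B$ if it is finite
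and continuous on $\overline B\setminus\{x_1,\dots,x_N\}$ and
\[
\phi=c_j\log|z-x_j|+O(1)\quad\text{near }x_j,\qquad c_j>0 .
\]
Fix $\sigma=2n/(2n-1)$, so that $\sigma>1$ and $\sigma(n-1)<n$.

\subsection{Concentration of the excess mass}

\begin{prop}\label{prop:poles}
Let $v\in C^\infty(\overline B)$ satisfy $Hv>0$ and $\det Hv>f$ on $\overline B$. For
$0<\varepsilon<1$ there is a subsolution $\phi$ with finitely many poles such that
\begin{equation}\label{phiClose}
\phi\le v+2\varepsilon,\qquad \|\phi-v\|_{L^1(B)}\le C\varepsilon,
\end{equation}
and, away from the poles,
\begin{equation}\label{smallExcess}
\det H\phi=f+g,\qquad g\ge0,\qquad \int_Bg^\sigma\le C\varepsilon .
\end{equation}
The constant depends only on $n$, $f$ and $v$.
\end{prop}

\begin{proof}
Let $q_x$ be the Hermitian form with complex Hessian $Hv(x)$. The ellipsoids
$\{q_x(z-x)\le r^2\}$ have uniformly bounded eccentricity. By the Vitali covering
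theorem there are finitely many disjoint ellipsoids
$E_j=\{q_{x_j}(z-x_j)\le r_j^2\}\subset B$, with $r_j\le\varepsilon$, such that
$|B\setminus\bigcup E_j|\le\varepsilon$ and
\[
|Hv-Hv(x_j)|\le\varepsilon,\qquad |f^{1/n}-f(x_j)^{1/n}|\le\varepsilon
\qquad\text{on }E_j .
\]
Let $\psi_j$ be the function of Lemma~\ref{lem:radial} for $E_j$, centered at $x_j$,
with $\theta=f(x_j)/\det Hv(x_j)$. Set
\[
\phi=v+2\varepsilon|z|^2+\sum_j\psi_j .
\]
Then \eqref{phiClose} holds, and $\phi$ is locally $C^{1,1}$ away from the $x_j$. Its
Monge-Amp\`ere measure there is given by the pointwise determinant.

On $E_j$ write $q=q_{x_j}(z-x_j)$ and $H\phi=N+P$, where
\[
N=Hv(x_j)+H\psi_j,\qquad P=Hv-Hv(x_j)+2\varepsilon I .
\]
Here $N>0$, $\det N=f(x_j)$, $|N|\le Cr_j^2/q$ and $\varepsilon I\le P\le3\varepsilon I$.
Minkowski's determinant inequality gives
$(\det H\phi)^{1/n}\ge f(x_j)^{1/n}+\varepsilon\ge f^{1/n}$. Expanding the determinant
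gives
\[
0\le g\le C\varepsilon\,(r_j^2/q)^{n-1}\qquad\text{on }E_j .
\]
Since $\sigma(n-1)<n$, we obtain $\int_{E_j}g^\sigma\le C\varepsilon|E_j|$. Outside the
ellipsoids $0\le g\le C$, and this set has measure at most $\varepsilon$. This proves
\eqref{smallExcess}. The function $\phi$ is plurisubharmonic away from the $x_j$ and
tends to $-\infty$ at these points. So it is plurisubharmonic in $B$, and it is a
subsolution.
\end{proof}

\subsection{Removal of the poles}

\begin{prop}\label{prop:remove}
Let $\phi$ be a subsolution with poles $x_1,\dots,x_N$, and let $0<\varepsilon<1$.
There are a smooth solution $u$ and $0<s<\varepsilon$ such that the balls
$\overline{B_s(x_j)}$ are disjoint and contained in $B$, and
\begin{align}
u&\le\phi+\varepsilon&&\text{on }\partial B\cup\bigcup\nolimits_j\partial B_s(x_j),
\label{upperSpheres}\\
u&\ge\phi-\varepsilon&&\text{outside a set of measure at most }\varepsilon .
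\label{lowerMeasure}
\end{align}
\end{prop}

\begin{proof}
After a unitary change of coordinates, the last coordinates $a_j$ of the points
$x_j$ are distinct. For an integer $k$ put
\[
m_j=\frac{c_j}{k},\qquad
\phi_1=\phi+\sum_jm_j\log\frac{|z_n-a_j|}{2},\qquad
\Phi_j(z)=\Phi(z-x_j),
\]
with $\Phi$ as in Lemma~\ref{lem:omit}. Then $\phi_1\le\phi$ is a subsolution. Fix $k$ so
large that $\phi_1\ge\phi-\varepsilon$ outside a set of measure $\varepsilon/2$.

Write $V_j(R)=\overline B\cap\{|\Phi_j|\le R\}$. By \eqref{PhiSize} this set lies in the
slab $|z_n-a_j|\le R^{1/(k+1)}$. Fix $R$ so small that these slabs are disjoint and
their union meets $B$ in measure at most $\varepsilon/2$. Since $km_j=c_j$,
\eqref{PhiSize} gives
\begin{equation}\label{modelForm}
\phi_1=m_j\log|\Phi_j|+O(1)\qquad\text{on }V_j(R).
\end{equation}

Choose numbers $\mu_j$ with
\begin{equation}\label{weights}
\frac{c_j}{k+1}<\mu_j<\frac{c_j}{k}.
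\end{equation}
For $0\le\delta\le1$ and a constant $T$ define
\[
I_{j,\delta}=\mu_j\log|\Phi_j-\delta e_1|+(\max f)^{1/n}|z|^2-T .
\]
These functions are subsolutions. Fix $T$ so large that, for all $j$,
\begin{equation}\label{outerCollar}
I_{j,0}<\phi_1-1\quad\text{on }\overline B\cap\{R/2\le|\Phi_j|\le R\},\qquad
\sup_{0\le\delta\le1}\max_{\overline B}I_{j,\delta}\le\min_{\partial B}\phi .
\end{equation}
By \eqref{modelForm} and $\mu_j<m_j$, there is $0<R'<R/2$ such that
\begin{equation}\label{innerCollar}
I_{j,0}>\phi_1+1\qquad\text{on }\overline B\cap\{0<|\Phi_j|\le R'\}.
\end{equation}
From now on $0<\delta<R'/4$ is so small that $|I_{j,\delta}-I_{j,0}|<1$ wherever
$|\Phi_j|\ge R'/2$. All the other parameters are independent of $\delta$. Define
\[
\underline u=
\begin{cases}
I_{j,\delta}&\text{on }V_j(R'),\\
\max\{I_{j,\delta},\phi_1\}&\text{on }V_j(R)\setminus V_j(R'/2),\\
\phi_1&\text{on }\overline B\setminus\bigcup_jV_j(R/2).
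\end{cases}
\]
The definitions agree on the overlaps, by \eqref{outerCollar} and
\eqref{innerCollar}. The function $I_{j,\delta}$ is smooth by Lemma~\ref{lem:omit}, and
$\phi_1$ is used only away from the hyperplanes $z_n=a_j$. Thus
$\underline u\in C(\overline B)$, and $\underline u$ is a subsolution by
Lemma~\ref{lem:sub}. By \eqref{outerCollar}, $\underline u\le\phi$ on $\partial B$.
Moreover, for every $j$,
\begin{equation}\label{belowBarrier}
\underline u\le\mu_j\log|\Phi_j-\delta e_1|+C_1\qquad\text{on }\overline B,
\end{equation}
with $C_1$ independent of $\delta$. On $V_j(R')$ this is the definition of
$\underline u$. Elsewhere $|\Phi_j-\delta e_1|\ge R'/2$, and $\underline u$ is bounded
above uniformly in $\delta$.

Choose $\varphi\in C^\infty(\partial B)$ with
$\underline u\le\varphi\le\underline u+\varepsilon$. Let $u$ be the smooth solution
with boundary values $\varphi$. By (C) we have $u\ge\underline u$, which gives
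\eqref{lowerMeasure}. Also $u\le\phi+\varepsilon$ on $\partial B$.

The right side of \eqref{belowBarrier} is smooth and plurisubharmonic, with zero
Monge-Amp\`ere measure. A second use of (C) therefore gives
\[
u\le\mu_j\log|\Phi_j-\delta e_1|+C_1+1\qquad\text{on }\overline B .
\]
Put $s=\delta^{1/(k+1)}$. On $\partial B_s(x_j)$ we have
$|\Phi_j-\delta e_1|\le2s^{k+1}$. Hence on this sphere
\[
u-\phi\le\bigl((k+1)\mu_j-c_j\bigr)\log s+C_2,
\]
with $C_2$ independent of $\delta$. The coefficient of $\log s$ is positive by
\eqref{weights}. Taking $\delta$ small completes the proof.
\end{proof}

\begin{prop}[Density of smooth solutions]\label{prop:density}
Every subsolution $v$ is an $L^1_{\loc}$ limit of smooth solutions. If
$v\in C(\overline B)$, the sequence can be chosen to satisfy \eqref{oneSided}.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:smooth} and a diagonal argument, we may assume that $v$
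satisfies the hypotheses of Proposition~\ref{prop:poles}. Given $\varepsilon$, take
$\phi$ and $g$ from that proposition, and $u$ and $s$ from
Proposition~\ref{prop:remove}. Let $h\le0$ be the function given by (K) for $g$. Then
$\sup|h|\le C\varepsilon^{1/(n\sigma)}$.

On $D=B\setminus\bigcup_j\overline{B_s(x_j)}$ we have
\[
\det H(u+h)\ge f+g=\det H\phi ,
\]
and $u+h\le\phi+\varepsilon$ on $\partial D$ by \eqref{upperSpheres}. By (C) and
\eqref{phiClose},
\[
u\le\phi+\varepsilon-h\le v+C\varepsilon^{1/(n\sigma)}\qquad\text{on }\overline D .
\]
In $B_s(x_j)$ the maximum principle gives
$u\le\max_{\partial B_s(x_j)}v+3\varepsilon\le v+C\varepsilon$. So
$\max_{\overline B}(u-v)\le C\varepsilon^{1/(n\sigma)}$. Together with
\eqref{lowerMeasure} and \eqref{phiClose}, this shows that $u\to v$ in measure as
$\varepsilon\to0$. The convergence therefore holds in $L^1_{\loc}$.
\end{proof}

\subsection{The complex Hessian}

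\begin{proof}[Completion of the proof of Theorem~\ref{thm:limits}]
Assume (i). Along a subsequence $Hu_k\to A$ almost everywhere. Hence $A\ge0$ and
$\det A=f$, so $A$ is admissible. For $\xi\in\EC^n$, Fatou's lemma applied to the
nonnegative functions $\sum(u_k)_{i\bar j}\xi_i\bar\xi_j$, multiplied by a nonnegative
test function, gives $Hv\ge A$.

Assume (ii). Convergence in $L^1_{\loc}$ and convergence in measure are both
metrizable. By Lemma~\ref{lem:smooth} we may thus assume that $v$ and $A$ are smooth
on $\overline B$, with $A>0$ and $S:=Hv-A>0$ there.

Let $0<\varepsilon<1$, and let $q_x$ now be the Hermitian form with complex Hessian
$S(x)$. Choose finitely many disjoint ellipsoids
$E_j=\{q_{x_j}(z-x_j)\le r_j^2\}\subset B$ with $r_j\le\varepsilon$, such that
$|S-S(x_j)|\le\varepsilon$ on $E_j$ and $|B\setminus\bigcup E_j|\le\varepsilon$. Put
\[
w=v+\varepsilon|z|^2+\sum_j\bigl(r_j^2-q_{x_j}(z-x_j)\bigr)^+ .
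\]
Then $w\in C(\overline B)$ and $|w-v|\le2\varepsilon$. Since
$(r^2-q)^+=\max\{r^2,q\}-q$, the part of $Hw$ carried by $\partial E_j$ is nonnegative.
In the interior of $E_j$ we have $Hw=A+S-S(x_j)+\varepsilon I$, so
\begin{equation}\label{nearA}
A\le Hw\le A+2\varepsilon I .
\end{equation}
Outside the ellipsoids $Hw\ge Hv\ge A$. Thus $w$ is a subsolution.

By Proposition~\ref{prop:density} there are smooth solutions $u_l\to w$ in
$L^1_{\loc}$ with $\limsup_l\max(u_l-w)\le0$. Choose a smooth function $0\le\chi\le1$,
compactly supported in the interior of $\bigcup E_j$, with
$|B\cap\{\chi\ne1\}|\le2\varepsilon$. By \eqref{nearA},
\[
\lim_{l\to\infty}\int\chi\bigl(\trace(A^{-1}Hu_l)-n\bigr)
=\int\chi\bigl(\trace(A^{-1}Hw)-n\bigr)\le C\varepsilon .
\]
The eigenvalues $\lambda_1,\dots,\lambda_n$ of $A^{-1}Hu_l$ are positive and have product
one. Hence
\[
\trace(A^{-1}Hu_l)-n=\sum_{i=1}^n(\lambda_i-1-\log\lambda_i).
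\]
Each summand is nonnegative, and is bounded away from zero when $\lambda_i$ is
bounded away from one. Letting $\varepsilon\to0$ and choosing $l=l(\varepsilon)$ large, we
obtain a sequence which satisfies (i) and \eqref{oneSided}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lusin}]
Choose a compact set $E_0\subset B$ with $|B\setminus E_0|<\varepsilon/2$ on which $A$ is
bounded. Let $u_0$ be any smooth solution. Put $\delta_0=1+\sup_{E_0}|Hu_0-A|$, and
$\delta_k=2^{-k}$ for $k\ge1$.

Suppose that $u_k$ is a smooth solution and $|Hu_k-A|\le\delta_k$ on a compact set
$E_k$. Choose $\chi_k\in C_c^\infty(B)$ with $0\le\chi_k\le1$ and $\chi_k=1$ on $E_k$, such
that
\begin{equation}\label{cutoff}
\int\chi_k\trace Hu_k\le\int_{E_k}\trace Hu_k+2^{-k}.
\end{equation}
Let $A_k=A$ on $E_k$ and $A_k=Hu_k$ elsewhere. This field is admissible, and
$v_k=u_k+\delta_k(|z|^2-2)$ satisfies $Hv_k\ge A_k$ and $v_k\le u_k-\delta_k$.
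Theorem~\ref{thm:limits} gives a smooth solution $u_{k+1}\le u_k$ and a compact set
$E_{k+1}\subset E_k$ with
\begin{gather*}
|Hu_{k+1}-A|\le\delta_{k+1}\ \text{ on }E_{k+1},\qquad
|E_k\setminus E_{k+1}|\le2^{-k-2}\varepsilon,\\
\|u_{k+1}-v_k\|_{L^1(B_{1/2})}\le2^{-k},\qquad
\Bigl|\int\chi_i\trace H(u_{k+1}-v_k)\Bigr|\le2^{-k}\quad(i\le k).
\end{gather*}

The sequence is decreasing and bounded in $L^1(B_{1/2})$. So its limit $u$ is
plurisubharmonic. The set $E=\bigcap E_k$ satisfies $|B\setminus E|<\varepsilon$. Passing
to the limit in $Hu_k\ge(A-\delta_kI)\mathbf 1_E$ gives $Hu\ge A\mathbf 1_E$. In the other
direction, $Hv_i=Hu_i+\delta_iI$ and \eqref{cutoff} give, for $k\ge1$,
\[
(\trace Hu)(E)\le\int\chi_k\trace Hu\le\int\chi_k\trace Hu_k+C2^{-k}
\le\int_{E_k}\trace A+C2^{-k}.
\]
The right side tends to $\int_E\trace A$. On $E$, the nonnegative matrix of measures
$Hu-A$ therefore has zero trace, so it vanishes.
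\end{proof}

\section{Bounded solutions without regular points}

\subsection{Lowering a solution along a hyperplane}
As in Proposition~\ref{prop:remove}, we add a small logarithmic term and replace
the result by a model function in a thin slab. Here the model is almost
constant, so the infimum of the solution hardly changes.

\begin{prop}\label{prop:lower}
Let $u\in C(\overline B)$ be a solution with $u\ge-M$. Let $|a|<1$ and
$\eta,\varepsilon>0$. There is a solution $\tilde u\in C(\overline B)$ such that
\[
-M-\eta\le\tilde u\le u,\qquad \|u-\tilde u\|_{L^1(B)}\le\varepsilon,\qquad
\tilde u\le-M\ \text{ on }\overline B\cap\{z_n=a\}.
\]
\end{prop}

\begin{proof}
Choose $\Lambda$ with $(\eta/4)^{n-1}\Lambda\ge\max f$, and then $0<r<1$ with
$\Lambda r^2\le\eta/4$. The function
\[
P=\frac\eta4\sum_{i<n}|z_i|^2+\Lambda|z_n-a|^2-M-\eta
\]
is a subsolution. On the slab $\overline B\cap\{|z_n-a|\le r\}$ it satisfies
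$-M-\eta\le P\le-M-\eta/2$.

Put $u_m=u+m\log(|z_n-a|/2)\le u$. Choose $m>0$ so small that
$m\log(2/r)\le\eta/4$ and $\|u-u_m\|_{L^1(B)}\le\varepsilon$. Then $u_m\ge-M-\eta/4$ where
$|z_n-a|\ge r$. In particular $u_m>P$ where $|z_n-a|=r$. Hence
\[
\underline u=
\begin{cases}
\max\{u_m,P\}&\text{if }|z_n-a|\le r,\\
u_m&\text{if }|z_n-a|\ge r
\end{cases}
\]
is a subsolution in $C(\overline B)$, with
$\max\{u_m,-M-\eta\}\le\underline u\le u$.

Let $\tilde u$ be the solution with boundary values $\underline u$. By (C) we have
$\underline u\le\tilde u\le u$, which gives the first two assertions. The restriction of
$\tilde u$ to $B\cap\{z_n=a\}$ is plurisubharmonic, and its boundary values are
$P\le-M$. The maximum principle gives the third.
\end{proof}

\subsection{A dense family of hyperplanes}

\begin{proof}[Proof of Theorem~\ref{thm:irregular}]
By Proposition~\ref{prop:density} it suffices to approximate a smooth solution
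$u_1$. Fix $\varepsilon>0$ and a sequence $(a_j)$ which is dense in the unit disc. Put
\[
M=1-\min_{\overline B}u_1,\qquad M_j=M-2^{1-j},
\]
so that $u_1\ge-M_1$ and $M_{j+1}=M_j+2^{-j}$. Proposition~\ref{prop:lower} gives
successively solutions $u_j\in C(\overline B)$ with
\[
-M_{j+1}\le u_{j+1}\le u_j,\qquad
\|u_j-u_{j+1}\|_{L^1(B)}\le4^{-j}\varepsilon,\qquad
u_{j+1}\le-M_j\ \text{ on }\{z_n=a_j\}.
\]
The decreasing limit $u\ge-M$ is a bounded solution, and
$\|u-u_1\|_{L^1(B)}\le\varepsilon$.

For $\eta>0$ the set $\{u<-M+\eta\}$ is open, because $u$ is upper semicontinuous. It
contains $B\cap\{z_n=a_j\}$ for all large $j$. So it is dense in $B$, and also in every
slice on which $z_1,\dots,z_{n-1}$ are constant. In particular $\inf_Bu=-M$. Since
$u_j\ge-M+2^{1-j}$,
\[
|\{u=-M\}|\le|\{u_j-u\ge2^{1-j}\}|\le2^{j-1}\sum_{i\ge j}4^{-i}\varepsilon
\longrightarrow0 .
\]
At every point the lower limit of $u$ equals $-M$. Thus $u$ is discontinuous
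wherever $u>-M$. This proves (a).

Suppose that one of the properties in (b) holds on a polydisc
$U'\times U''\subset B$, where $U''$ is a disc in the variable $z_n$. By Fubini's
theorem it holds on almost every slice $\{z'\}\times U''$. In real dimension two,
functions in $W^{2,1}$, or in $W^{1,p}$ with $p>2$, have continuous representatives.
On such a slice the representative is at most $-M+\eta$ almost everywhere in a
dense open set, and hence everywhere. As $\eta$ is arbitrary, $u=-M$ almost
everywhere in $U'\times U''$. This contradicts (a).
\end{proof}

\appendix
\section{Regularization of subsolutions}

\begin{lemma}\label{lem:smooth}
Let $v$ be plurisubharmonic in $B$, let $A$ be admissible, and suppose $Hv\ge A$.
There are $v_k\in C^\infty(\overline B)$ and admissible $A_k\in C^\infty(\overline B)$ with
$Hv_k>A_k>0$ on $\overline B$, such that $v_k\to v$ in $L^1_{\loc}$ and $A_k\to A$ in
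measure. If $v\in C(\overline B)$, then $v_k\to v$ uniformly.
\end{lemma}

\begin{proof}
Since $0\le A\le Hv$, we have $A\in L^1_{\loc}$. For $0<\lambda<1$ put
$v^\lambda(z)=\lambda^{-2}v(\lambda z)$ and $A^\lambda(z)=A(\lambda z)$. Then
$Hv^\lambda\ge A^\lambda$ on the ball of radius $1/\lambda$. Let $\rho$ be a standard
mollifier of radius $(1-\lambda)/2$.

Fix $\varepsilon>0$. The function $\det^{1/n}$ is concave on nonnegative matrices. So
for $\lambda$ close to one,
\[
\det(A^\lambda*\rho)^{1/n}\ge f^{1/n}(\lambda\,\cdot)*\rho\ge f^{1/n}-\varepsilon
\qquad\text{on }\overline B .
\]
Hence $\tilde A=A^\lambda*\rho+\varepsilon I$ satisfies $\det\tilde A\ge f$. Define
\[
A'=(f/\det\tilde A)^{1/n}\tilde A,\qquad v'=v^\lambda*\rho+2\varepsilon|z|^2 .
\]
Then $A'$ is smooth and admissible, and
$Hv'\ge\tilde A+\varepsilon I\ge A'+\varepsilon I$. As $\varepsilon\to0$ and $\lambda\to1$,
we have $v'\to v$ and $\tilde A\to A$ in $L^1_{\loc}$. Since $\det A=f>0$, it follows that
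$A'\to A$ in measure. The convergence of $v'$ is uniform when $v\in C(\overline B)$.
\end{proof}

\end{document}
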